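\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
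\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Circle Bundles and Seifert Manifolds Bounding Rationally Convex Domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which circle bundles over closed surfaces bound rationally convex strictly pseudoconvex domains in $\C^2$, with no assumption on the topology of the domain. These are also the only circle bundles that occur as contact type hypersurfaces in $\R^4$. This strengthens the classification of rationally convex disk bundles by Nemirovski and Siegel. The classification extends to all Seifert manifolds except those having orientable base, non-negative Euler number and at least three exceptional fibers. Our main tool constrains the definite four-manifolds obtained by replacing the inside of a contact type hypersurface with an arbitrary smooth filling. It also gives a new proof that there is no Lagrangian Klein bottle in $\R^4$.
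\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact subset of $\C^2$ is \emph{rationally convex} if its complement is a union of complex algebraic curves. By a \emph{rationally convex domain} we mean a rationally convex set which is the closure of a smoothly bounded strictly pseudoconvex domain. In higher dimensions the topology of such domains is governed by Morse theory alone, by the work of Cieliebak and Eliashberg \cite{CE}. Nemirovski and Siegel showed that $\C^2$ behaves differently, by settling the case of disk bundles.

\begin{notation}\hspace{1cm}
\begin{itemize}
\item $D(\chi,e)$ and $\tD(\chi,e)$ are the disk bundles with oriented total space and Euler number $e$ over the closed orientable, respectively non-orientable, surface of Euler characteristic $\chi$.
\item $M(\chi,e)$ and $\tM(\chi,e)$ are their oriented boundaries.
\end{itemize}
Diffeomorphisms preserve orientations. A closed connected hypersurface in $\R^4$ is oriented as the boundary of the compact region it encloses.
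\end{notation}

\begin{theorem}{\normalfont (Nemirovski--Siegel \cite{NS})}\label{NStheorem}
The disk bundles diffeomorphic to rationally convex domains in $\C^2$ are $D(\chi,0)$ with $\chi\neq 2$ and $\tD(\chi,e)$ with
\begin{equation}\label{range}
e\equiv 2\chi \pmod 4,\qquad 2\chi-4\le e\le-\chi,\qquad (\chi,e)\neq(1,-2),\,(0,0).
\end{equation}
\end{theorem}

The obstructions in this theorem make use of the zero section, through the adjunction inequality for Stein surfaces. They leave open whether an excluded circle bundle could bound some other rationally convex domain.

\begin{question}
Which circle bundles, and more generally which Seifert manifolds, bound rationally convex domains in $\C^2$?
\end{question}

Recall that a hypersurface in $(\R^4,\omega_\std)$ has \emph{contact type} if it is transverse to a Liouville vector field defined near it. Our main result answers the question for circle bundles, and shows that this weaker condition already forces the answer.

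\begin{theorem}\label{maintheorem}
Let $Y$ be $M(\chi,e)$ or $\tM(\chi,e)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $Y$ is diffeomorphic to the boundary of a rationally convex domain in $\C^2$.
\item[(b)] $Y$ is diffeomorphic to a contact type hypersurface in $(\R^4,\omega_\std)$.
\item[(c)] $Y$ is one of the following:
\begin{itemize}
\item $M(\chi,0)$ or $M(\chi,1)$, over a base of any genus, or $M(2,-1)=S^3$;
\item $\tM(\chi,e)$ with $(\chi,e)$ as in \eqref{range}.
\end{itemize}
\end{enumerate}
When the base is non-orientable, the region enclosed by any hypersurface as in {\rm (b)} has the integral homology of the base.
\end{theorem}

So all of the non-orientable restrictions in Theorem~\ref{NStheorem} are properties of the boundary alone. Over orientable surfaces one further family appears, and in positive genus it appears with only one of its two orientations.

We also treat exceptional fibers. For a Seifert fibration over an orientable base, $e\in\Q$ denotes the Euler number, with the same sign convention as above. Thus the Hopf fibration has $e=-1$.

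\begin{theorem}\label{seiferttheorem}
Let $Y\to B$ be a Seifert fibration of a closed connected oriented three-manifold, with $n$ exceptional fibers.
\begin{enumerate}
\item If $B$ is non-orientable and $n\ge1$, then $Y$ does not satisfy {\rm (b)}.
\item If $B$ is orientable and $e<0$, then $Y$ satisfies {\rm (b)} only if $Y\cong S^3$.
\item If $B$ is orientable and $e>0$, then $Y$ satisfies {\rm (b)} only if $H_1(Y;\Z)$ is torsion-free.
\item If $B$ is orientable and $n\le 2$, then $Y$ satisfies {\rm (a)} when $e=0$, and also when $e>0$ and $H_1(Y;\Z)$ is torsion-free.
\end{enumerate}
\end{theorem}

Since (a) always implies (b), the two theorems decide both properties unless $B$ is orientable, $e\ge0$ and $n\ge3$. We do not settle that range, where we obtain only the necessary condition (3).

The two exceptions in \eqref{range} were excluded in \cite{NS} by replacing the domain with another \emph{symplectic} filling and applying the Gromov--McDuff theorem. This requires a classification of the tight contact structures on the boundary. The next theorem lets us use \emph{smooth} fillings, so that we never need to identify the contact structure.

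\begin{theorem}\label{gluingtheorem}
Let $W\subset(\R^4,\omega_\std)$ be a compact region with connected contact type boundary $Y$, and let $X=S^4\setminus\Int W$. Let $V$ be any compact connected oriented smooth four-manifold with $\bdy V=Y$. If $Z=V\cup_YX$ has $b^+(Z)=0$, then the restriction maps
\[
H^1(Z;\Z)\to H^1(X;\Z)\qquad\text{and}\qquad H^2(Z;\Z)\to H^2(X;\Z)
\]
are zero.
\end{theorem}

The closest earlier results concern rational homology spheres. Mark and Tosun \cite{MT} proved that Brieskorn homology spheres, oriented as singularity links, do not satisfy (b). They also observed that the argument of \cite{NS} excludes $\tM(1,-2)$. Further obstructions for Seifert manifolds over $S^2$ appear in \cite{ACM,CM}. The role of strict pseudoconvexity is examined in \cite{NRS}. Embeddings of Seifert manifolds in $S^4$, with no symplectic condition, are studied in \cite{CH,Dd,Hi}. In particular, Donald \cite{Dd} glues definite plumbings to the complementary regions, as we do.

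The proof of Theorem~\ref{gluingtheorem} combines Taubes's estimate for the Seiberg--Witten equations \cite{Ta} with the dilation of conical ends used by Kronheimer--Mrowka \cite{KM} and Mrowka--Rollin \cite{MR}. It was suggested by the fact that weakly exact cobordisms preserve the class of the empty set in embedded contact homology \cite{Hu,HT}. We postpone this proof to \S\ref{SWsection}. The obstructions are derived in \S\ref{obstructionssection} and \S\ref{exceptionssection}, and the domains are constructed in \S\ref{constructionssection}.

\section{Connections with symplectic and smooth topology}

We first recall why (a) implies (b). By Duval--Sibony \cite{DS} and Nemirovski \cite{N1}, a rationally convex domain has a strictly plurisubharmonic defining function $\phi$ such that $dd^c\phi$ extends to a K\"ahler form on $\C^2$. The extension can be taken standard at infinity \cite{CE}, and it is then symplectomorphic to $\omega_\std$ by Gromov's theorem \cite{Gr}. The gradient of $\phi$ is a Liouville field transverse to the boundary.

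From now on, except in \S\ref{constructionssection}, the symbols $W$, $Y$ and $X$ are as in Theorem~\ref{gluingtheorem}. The Liouville field along $Y$ points out of $W$. Otherwise the region between $Y$ and a large sphere would have disconnected convex boundary with the standard $S^3$ as one component, which is impossible by a theorem of McDuff \cite{Mc}.

Homology has integer coefficients unless stated otherwise. Let $T$ be the torsion subgroup of $H_1(Y)$. The Mayer--Vietoris sequence and Alexander duality give, for $i=1,2$,
\begin{equation}\label{splitting}
H_i(Y)\cong H_i(W)\oplus H_i(X),\quad H^i(Y)\cong H^i(W)\oplus H^i(X),\quad H_i(W)\cong H^{3-i}(X).
\end{equation}
Hence the torsion subgroups of $H_1(W)$ and $H_1(X)$ are isomorphic, and each has order $\sqrt{|T|}$. Both $W$ and $X$ have zero intersection form. For a filling $V$ of $Y$ we put
\[
K_V=\ker\big(H_1(Y)\to H_1(V)\big),
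\]
and we define $K_W$ and $K_X$ in the same way. We will use Theorem~\ref{gluingtheorem} in the following form.

\begin{corollary}\label{workingcorollary}
Let $V$ be a compact connected oriented smooth four-manifold with $\bdy V=Y$ and $b^+(V)=0$.
\begin{enumerate}
\item If $K_V\cap K_X$ is finite, then it is zero.
\item If $K_V$ is finite, then $H_1(X)$ is finite of order $\sqrt{|T|}$, and $K_V$ injects into $H_1(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $K_V\cap K_X$ is finite, the Mayer--Vietoris sequence shows that $H_2(Z;\Q)$ is spanned by classes from $V$ and from $X$. The latter come from $Y$ by \eqref{splitting}, and hence also from $V$. So $b^+(Z)=0$ and Theorem~\ref{gluingtheorem} applies.

The group $K_V\cap K_X$ is the image of the connecting map $H_2(Z)\to H_1(Y)$. This map is Poincar\'e dual to the restriction $H^2(Z)\to H^2(Y)$, which factors through $H^2(X)$ and therefore vanishes. This proves (1).

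If $K_V$ is finite, then $H^1(V;\Q)\to H^1(Y;\Q)$ is onto. Every class in $H^1(X;\Q)$ then extends to $Z$, and so is zero. Together with (1), this gives (2).
\end{proof}

\begin{example}\label{resolution}
Let $Y\to B$ be a Seifert fibration. Its mapping cylinder is an orbifold disk bundle with one cyclic quotient singularity for each exceptional fiber. Resolving these singularities replaces cones on lens spaces by simply connected negative definite plumbings, and gives a smooth filling $P$ of $Y$. We have $H_1(P)=H_1(B)$. The space $H_2(P;\Q)$ is the orthogonal sum of $H_2(B;\Q)$ and a negative definite subspace, and $[B]^2=e$ when $B$ is orientable.

Suppose that $B$ is non-orientable or that $e<0$. Then $b^+(P)=0$. Moreover the fibers represent torsion classes in $H_1(Y)$, so $K_P$ is finite and Corollary~\ref{workingcorollary}(2) applies to $P$.
\end{example}

\section{Obstructions}\label{obstructionssection}

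In this section $Y\to B$ is a Seifert fibration of a contact type hypersurface, and $f\in H_1(Y)$ is the class of a regular fiber.

\subsection{Orientable base}

Suppose that $B$ is orientable of genus $g$ and that $e\ne0$. Then $T$ is generated by the classes of the fibers, and $H^1(Y;\R)=H^1(B;\R)$ is a symplectic vector space. The next lemma is a form of a result of Hillman \cite[\S7]{Hi}.

\begin{lemma}\label{lagrangianlemma}
The subspaces $H^1(W;\R)$ and $H^1(X;\R)$ of $H^1(B;\R)$ are Lagrangian. In particular $b_1(X)=g$.
\end{lemma}

\begin{proof}
The subspaces are complementary, so it suffices to show that they are isotropic. Let $\mu,\nu$ be closed $1$-forms on $W$ whose restrictions to $Y$ are pulled back from $B$, and suppose that $\int_B\mu\wedge\nu\ne0$. Since $e\ne0$, we have $\mu\wedge\nu|_Y=c\,d\eta$ for a connection form $\eta$ and a constant $c\ne0$. By \eqref{splitting} it follows that $\mu\wedge\nu=du$ on $W$. As $u|_Y-c\eta$ is closed,
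\[
0=\int_W\mu\wedge\nu\wedge\mu\wedge\nu=\int_Yu\wedge du=c^2\int_Y\eta\wedge d\eta .
\]
The last integral is a non-zero multiple of $e$, a contradiction. The same argument applies to $X$.
\end{proof}

\begin{proposition}\label{orientableproposition}
If $B$ is orientable and $e\ne0$, then $T=0$. If $e<0$, then also $g=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lagrangianlemma}, $L=K_X\otimes\Q$ is Lagrangian in $H_1(B;\Q)$. Choose a subsurface $B_0\subset B$ of genus $g$ with one boundary component and no cone points. The group $Sp(2g,\Z)$ is transitive on rational Lagrangian subspaces, so some diffeomorphism supported in $\Int B_0$ carries $L$ to a complement of $L$. Using a trivialization over $B_0$, lift it to a diffeomorphism $\varphi$ of $Y$ which is the identity elsewhere. Then $\varphi_*$ fixes $T$ pointwise.

Let $V$ be $X$ with the opposite orientation, with its boundary identified with $Y$ by $\varphi$. Then $b^+(V)=0$ and $K_V=\varphi_*K_X$. The group $K_V\cap K_X$ is finite and contains the torsion of $K_X\cong H_1(W)$. By Corollary~\ref{workingcorollary}(1) this torsion vanishes, so $T=0$.

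If $e<0$, then $b_1(X)=0$ by Example~\ref{resolution}, and so $g=0$.
\end{proof}

This proves Theorem~\ref{seiferttheorem}(3). For a circle bundle with $e\neq0$ we have $|T|=|e|$, so it also proves (b)$\Rightarrow$(c) in Theorem~\ref{maintheorem} when the base is orientable. Finally, a Seifert integral homology sphere with $e<0$ is either $S^3$ or a Brieskorn sphere with its link orientation. Theorem~\ref{seiferttheorem}(2) therefore follows from the next result.

\begin{theorem}{\normalfont (Mark--Tosun \cite[Theorem 1.1]{MT})}
No Brieskorn homology sphere $\Sigma(a_1,\dots,a_n)$ with $n\ge3$ and all $a_j\ge2$, oriented as a singularity link, is diffeomorphic to a contact type hypersurface in $(\R^4,\omega_\std)$.
\end{theorem}

\subsection{Non-orientable base}

Now let $B$ be the connected sum of $h=2-\chi$ projective planes.

\begin{proposition}\label{nofibers}
The fibration has no exceptional fibers. Moreover $T\cong(\Z/2)^2$, the group $H_1(X)\cong\Z/2$ is generated by the image of $f$, and $W$ has the integral homology of $B$.
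\end{proposition}

\begin{proof}
Let $p_1,\dots,p_n$ be the multiplicities of the exceptional fibers. The usual presentation of $H_1(Y)$ gives $H_1(Y)=\Z^{h-1}\oplus T$, where $T$ has generators $f,x_1,\dots,x_n,v$ and relations
\[
2f=0,\qquad p_jx_j+q_jf=0,\qquad x_1+\dots+x_n+2v=q_0f
\]
for some integers $q_j$. Thus $|T|=4p_1\cdots p_n$.

For the filling $P$ of Example~\ref{resolution}, the subgroup $K_P$ is generated by $f$ and the $x_j$, and has index two in $T$. Corollary~\ref{workingcorollary}(2) gives
\[
|T|/2\le|H_1(X)|=\sqrt{|T|}.
\]
Hence $|T|=4$, there are no exceptional fibers, and $K_P=\langle f\rangle$ maps isomorphically onto $H_1(X)\cong\Z/2$. The remaining claims follow from \eqref{splitting} and $H_3(W)=0$.
\end{proof}

This proves Theorem~\ref{seiferttheorem}(1) and the last sentence of Theorem~\ref{maintheorem}. We now have $Y=\tM(\chi,e)$ and $P=\tD(\chi,e)$. The first restriction on $e$ comes from Massey's argument \cite{Ma}; compare \cite{CH}.

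\begin{lemma}\label{masseylemma}
We have $|e|\le2h$ and $e\equiv2h\pmod4$.
\end{lemma}

\begin{proof}
The manifold $Z=P\cup X$ has Euler characteristic $2$ and signature $0$. Since $f$ generates $H_1(X)\cong\Z/2$, the connected double cover $X'\to X$ extends to a double cover $Z'\to Z$ branched along the zero section of $P$.

The generator of $H^1(X;\Z/2)$ does not lift to $\Z/4$, so its square is non-zero. The Gysin sequence then gives $H^1(X';\Z/2)=0$. As $H_1(X')\to H_1(Z')$ is onto, $b_1(Z')=0$. The Euler characteristic of $Z'$ is $2+h$, so $b_2(Z')=h$. By the $G$-signature theorem, $\sigma(Z')=-e/2$. The lemma follows because $|\sigma|\le b_2$ and $\sigma\equiv b_2\pmod 2$.
\end{proof}

For the sharp upper bound on $e$ we cannot use the adjunction inequality, since $W$ is not known to contain a copy of $B$. The following result takes its place.

\begin{theorem}{\normalfont (Ozsv\'ath--Szab\'o \cite{OS1,OS2})}\label{OStheorem}
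Let $g\ge1$ and $m\ge2g$, and let $\xi$ be a contact structure on $M(2-2g,m)$ with $c_1(\xi)=0$. Then every strong symplectic filling of $\xi$ has $b^+=0$.
\end{theorem}

Indeed, by \cite[Theorem 5.6]{OS2} the reduced Heegaard Floer homology of this manifold over $\Z/2$ vanishes in every torsion spin$^c$ structure. By duality the same holds for the opposite orientation. On the other hand, a filling with $b^+>0$ makes the reduced contact invariant non-zero \cite[Theorem 4.2]{OS1}. The twisting of coefficients in that theorem is trivial for a strong filling. Its proof applies over $\Z/2$, since the closed invariant on which it rests equals $\pm1$.

\begin{proposition}\label{upperbound}
If $h\ge2$, then $e\le h-2$.
\end{proposition}

\begin{proof}
Let $w\colon H_1(Y)\to\Z/2$ be the pullback of the orientation character of $B$. We first show that $w$ extends over $W$. Equivalently, $w$ must vanish on $K_W\cong H_1(X)$, which has order two. For $h=2$ this holds because $w$ is the reduction of an integral class.

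For $h\ge3$ we claim that $K_W=\langle f\rangle$, which suffices since $w(f)=0$. If not, $f$ maps to the element of order two in $H_1(W)\cong\Z^{h-1}\oplus\Z/2$. Choose a character $\epsilon\colon H_1(W)\to\{\pm1\}$ with $\epsilon(f)=-1$, and let $\Q_\epsilon$ be the associated local system. The fibers of $Y$ are $\Q_\epsilon$-acyclic, hence so is $Y$. Therefore
\[
H_1(W;\Q_\epsilon)\cong H_1(W,Y;\Q_\epsilon)\cong H^3(W;\Q_\epsilon).
\]
By Alexander duality $H^3(W;\Z/2)=0$. By the Gysin sequence the same holds for the double cover defined by $\epsilon$, so the twisted groups of $W$ vanish in degree three. Thus $H_*(W;\Q_\epsilon)$ is concentrated in even degrees. This contradicts $\chi(W)=2-h<0$ and proves the claim.

Let $W'\to W$ and $P'\to P$ be the double covers defined by $w$. With $g=h-1$ we have $P'=D(2-2g,2e)$. Also $W'$ is a strong filling of a contact structure with $c_1=0$ on $\bdy P'$. The closed manifold $W'\cup(-P')$ is an unbranched double cover of $W\cup(-P)$, so
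\[
\sigma(W')-\sigma(P')=2\big(\sigma(W)-\sigma(P)\big)=0.
\]
If $e\ge h-1$, then $\sigma(W')=\sigma(P')=1$ and $2e\ge2g$. This contradicts Theorem~\ref{OStheorem}.
\end{proof}

Lemma~\ref{masseylemma} and Proposition~\ref{upperbound} leave only the pairs in \eqref{range} and the pairs $(1,\pm2)$ and $(0,0)$. We exclude these three in \S\ref{exceptionssection}.

\section{Constructions}\label{constructionssection}

The non-orientable bundles in Theorem~\ref{maintheorem}(c) bound rationally convex domains by the constructions of \cite{NS}. Here we prove Theorem~\ref{seiferttheorem}(4), which includes $M(\chi,0)$ and $M(\chi,1)$.

\subsection{Domains invariant under a circle action}

Fix coprime integers $p,q\ge1$, an integer $g\ge0$ and $\delta\in\{0,1\}$. Let $\C^*$ act on $\C^2$ by $t\cdot(z,w)=(t^pz,t^{-q}w)$. The monomial $u=z^qw^p$ is invariant. Put
\[
\phi_0=|z|^2+|w|^2+\delta|z|^{-2},\qquad
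\phi=\phi_0+\varepsilon\sum_{j=1}^g|u-c_j|^{-2},\qquad W=\{\phi\le3\}.
\]
The points $c_j$ and the number $\varepsilon>0$ are chosen as follows.

For $c\ne0$ the curve $\{u=c\}$ is a single $\C^*$-orbit, on which $\phi_0$ is a proper strictly convex function of $\log|t|$. When $\delta=1$, the same is true of the part of $\{u=0\}$ where $\phi_0$ is finite. When $\delta=0$, the quotient of $\{u=0\}$ by $S^1$ is a line on which $\phi_0$ increases in both directions from the origin. In all cases the minimum of $\phi_0$ on $\{u=c\}$ is a continuous proper function $m(|c|)$. It satisfies $m(0)=2\delta$, and it is smooth with positive derivative for $c\neq0$.

Choose distinct non-zero points $c_j$ in the open disk $\{m(|c|)<3\}$. For small $\varepsilon$, the set
\[
G=\Big\{c\in\C\;:\;m(|c|)+\varepsilon\sum_j|c-c_j|^{-2}\le3\Big\}
\]
is a disk with $g$ holes, cut out transversely and containing $0$ in its interior. It follows that $3$ is a regular value of the strictly plurisubharmonic function $\phi$, and that $W$ is compact and connected.

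The set $W$ is rationally convex. Indeed, $\phi=|F|^2$ for a vector $F$ of rational functions whose polar curves miss $W$. Suppose that $x\notin W$ lies on none of these curves. Take a complex affine hyperplane through $F(x)$ which misses the closed ball of radius $\sqrt3$. The closure of its preimage is an algebraic curve through $x$ disjoint from $W$.

\subsection{Identifying the boundary}

The circle acts on $\bdy W$ without fixed points. Over each interior point of $G$ there are two orbits in $\bdy W$, and over each boundary point there is one. So $\bdy W$ is Seifert fibered over the double of $G$, which has genus $g$. Exceptional orbits can lie only on the coordinate axes.

Let $\delta=0$. Each axis meets $\bdy W$ in one orbit, and the multiplicities are $p$ and $q$. The origin is the only fixed point in $W$. By Stokes' theorem applied to the curvature of a connection, $\bdy W$ has the same Euler number as a small sphere about the origin. The action with weights $(p,q)$ on $S^3$ has Euler number $-1/(pq)$, and conjugating $w$ reverses the orientation. Hence $e=1/(pq)$.

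Conversely, suppose that $Y$ has $e>0$ and at most two exceptional fibers, with Seifert invariants $(p,\beta_1)$ and $(q,\beta_2)$, where $p,q\geq1$. The torsion of $H_1(Y)$ has order $pqe$. If it is trivial, then $e=1/(pq)$. The congruence $\beta_1/p+\beta_2/q\equiv-e\pmod 1$ now forces $p$ and $q$ to be coprime, and it determines $\beta_1$ modulo $p$ and $\beta_2$ modulo $q$. By the classification of Seifert fibrations, $Y$ is one of the boundaries just constructed.

Let $\delta=1$. The action on $W$ has no fixed point, so $e=0$. The $w$-axis misses $W$, and the $z$-axis meets $\bdy W$ in two orbits of multiplicity $p$. Their invariants are $(p,\beta)$ and $(p,-\beta)$ with $\beta q\equiv\pm1\pmod p$. Varying $p$, $q$ and $g$ gives every Seifert fibration over an orientable base with $e=0$ and $n\le2$. This proves Theorem~\ref{seiferttheorem}(4).

\section{$\tM(1,\pm2)$ and $\tM(0,0)$ are not of contact type}\label{exceptionssection}

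These manifolds are excluded for a common reason.

\begin{lemma}\label{symmetrylemma}
Each of $\tM(1,\pm2)$ and $\tM(0,0)$ has an orientation preserving diffeomorphism which cyclically permutes the three non-zero elements of $T\cong(\Z/2)^2$.
\end{lemma}

\begin{proof}
We use the descriptions in \cite[\S5, \S6]{NS}. Up to orientation, $\tM(1,\pm2)$ is the projectivized cotangent bundle of $\RP^2$. This is the manifold $S^3/Q_8$ of ordered triples of orthogonal lines in $\R^3$. Permuting the lines cyclically permutes the classes of $i,j,k$ in $H_1=Q_8/\{\pm1\}$.

The manifold $\tM(0,0)$ is the torus bundle with monodromy $-\mathrm{id}$, and $T=\Z^2/2\Z^2$. An element of order three in $SL(2,\Z)$ acts fiberwise and has the required effect. Both diffeomorphisms have order three, so they preserve orientation.
\end{proof}

Suppose that one of these manifolds is a contact type hypersurface $Y$. By Proposition~\ref{nofibers}, $H_1(X)\cong\Z/2$. Attach the disk bundle $P$ to $Y$ by each of the three powers of the diffeomorphism in Lemma~\ref{symmetrylemma}. The kernels of the resulting fillings are the three subgroups of order two in $T$. By Corollary~\ref{workingcorollary}(2), every non-zero element of $T$ has non-zero image in $H_1(X)$. This is impossible, since $|T|=4$.

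Theorems~\ref{maintheorem} and \ref{seiferttheorem} are now proved, assuming Theorem~\ref{gluingtheorem}.

\begin{remark}
A Lagrangian Klein bottle has a neighborhood with contact type boundary $\tM(0,0)$. We therefore recover Shevchishin's theorem \cite{Sh} that $\R^4$ contains no Lagrangian Klein bottle, which is an input to the proof in \cite{NS}. Nemirovski's proof of that theorem \cite{N2} also reglues a neighborhood of the Klein bottle, but needs the regluing to be symplectic.
\end{remark}

\begin{remark}
The necessity part of Theorem~\ref{NStheorem} follows too, for all regions with contact type boundary. The non-orientable case is contained in Theorem~\ref{maintheorem}. An embedded $D(\chi,e)$ has $e=0$ for homological reasons. Finally, $W\cong D(2,0)$ would give $b_1(X)=1$, contradicting Corollary~\ref{workingcorollary}(2) for $V=S^1\times B^3$.
\end{remark}

\section{Smooth fillings and the Seiberg--Witten equations}\label{SWsection}

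It remains to prove Theorem~\ref{gluingtheorem}. We assume throughout that $b^+(Z)=0$. Let $U\subset\R^4$ be a closed round ball containing $W$ in its interior, and put $X_0=U\setminus\Int W$. The inclusion $X_0\subset X$ induces isomorphisms on $H^1$ and $H^2$. Call a spin$^c$ structure $\fs$ on $Z$ \emph{sharp} if $c_1(\fs)^2=-b_2(Z)$.

\begin{proposition}\label{sharpproposition}
Suppose that $\fs$ is a sharp spin$^c$ structure on $Z$. Then $\fs|_{X_0}$ is the canonical spin$^c$ structure of $\omega_\std$, and every loop in $X_0$ is trivial in $H_1(Z;\Q)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{gluingtheorem}]
By Donaldson's theorem \cite{Do}, there are classes $y_j\in H^2(Z)$ with $y_j\cdot y_k=-\delta_{jk}$ which form a basis modulo torsion. Choose $\fs$ with $c_1(\fs)=\sum y_j$ modulo torsion. Then $\fs$ is sharp, so the proposition gives the assertion about $H^1$. The structures $\fs-y_j$, and $\fs+t$ for torsion $t\in H^2(Z)$, are also sharp. They all have the same restriction to $X_0$, so the classes $y_j$ and $t$ restrict to zero. These classes generate $H^2(Z)$.
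\end{proof}

The rest of the section proves Proposition~\ref{sharpproposition}.

\subsection{Dilating the symplectic side}

After rescaling, embed $U$ symplectically in the complement of a line of area $1$ in $(\CP^2,\omega)$. Put
\[
C=\CP^2\setminus\Int W,\qquad N=V\cup_YC=Z\#\CP^2 .
\]
Then $b^+(N)=1$. Let $\ell\in H^2(N)$ be dual to the line.

On a collar of $Y$ in $C$ we have $\omega=d(\rho^2\lambda)$, where $\lambda$ is a contact form, $\rho\ge1$, and $Y=\{\rho=1\}$. Choose a compatible almost complex structure on $C$ which is invariant under dilations of $\rho$ on this collar. For $\tau\ge4$ let
\[
C_\tau=([1,\tau]\times Y)\cup C,\qquad N_\tau=V\cup C_\tau\cong N .
\]
Give $C_\tau$ the symplectic form $\omega_\tau$ equal to $d(\rho^2\lambda)$ on the neck $[1,\tau]\times Y$ and to $\tau^2\omega$ on $C$. Extend the almost complex structure over the neck by dilation invariance. Extend the associated metric over $V$, independently of $\tau$.

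The metric is conical on the neck, and on $C$ it is $\tau^2$ times a fixed metric. Hence its curvature and the Nijenhuis tensor are bounded independently of $\tau$. So is the curvature of the canonical spin$^c$ connection $A_0$ on $C_\tau$, whose Dirac operator is $\sqrt2(\dbar+\dbar^*)$.

Fix two cutoff functions $\kappa,\psi\colon N_\tau\to[0,1]$ which vanish on $V$, equal $1$ on $C$, and depend only on $\rho$ on the neck. We take $\kappa=0$ near $\rho=1$ and $\kappa=1$ for $\rho\ge2$. We take $\psi=0$ for $\rho\le2$ and $\psi=1$ for $\rho\ge3$. Let $\Omega_\tau$ be the closed $2$-form equal to $0$ on $V$, to $d(\kappa\rho^2\lambda)$ on the neck, and to $\tau^2\omega$ on $C$.

\begin{lemma}\label{classlemma}
We have $[\Omega_\tau]=\tau^2\ell$ in $H^2(N;\R)$.
\end{lemma}

\begin{proof}
The integral of $\Omega_\tau$ over the line is $\tau^2$, so $[\Omega_\tau]=\tau^2\ell+y$ with $y\in H^2(Z;\R)$. On $Y$, the form $\lambda$ differs by a closed form from a primitive of $\omega$ defined on all of $W$. Hence $\int_Y\lambda\wedge d\lambda=\int_W\omega^2$, and
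\[
[\Omega_\tau]^2=\tau^4\int_Y\lambda\wedge d\lambda+\tau^4\int_C\omega^2=\tau^4 .
\]
Thus $y^2=0$. Since $Z$ is definite, $y=0$.
\end{proof}

\subsection{The energy estimate}

Let $\ft$ be the connected sum of $\fs$ with the canonical spin$^c$ structure of $\CP^2$, so that $c_1(\ft)=c_1(\fs)+3\ell$. Let $\fu$ be either $\ft$ or its conjugate $\overline\ft$. On $C_\tau$ the positive spinor bundle of $\fu$ is $E\oplus(E\otimes\Lambda^{0,2})$ for a Hermitian line bundle $E$. We write spinors there as $\Phi=(\alpha,\beta)$.

Classes in the image of $H_2(Y;\R)\to H_2(Z;\R)$ have square zero, and so they vanish. Since also $c_1(\omega)|_Y=0$, the class $c_1(E)|_Y$ is torsion. We can therefore fix a unitary connection $a_1$ on $E|_C$ which near $Y$ is the pullback of a flat connection on $Y$. Extend it over the neck by pullback. Its curvature $F_{a_1}$ is supported in $\Int C$. It is uniformly bounded, and its $L^2$ norm is independent of $\tau$ by conformal invariance.

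Extend $A_0\otimes a_1$ over $V$, independently of $\tau$, to a spin$^c$ connection $A_1$. Any spin$^c$ connection for $\fu$ is $A=A_1+b$ for an imaginary $1$-form $b$ on $N_\tau$. On $C_\tau$ we put $a=a_1+b$. For a constant $r\ge1$, consider the equations
\begin{equation}\label{SW}
D_A\Phi=0,\qquad \cl\Big(d^+b+F_{a_1}^++\frac{ir}4\kappa\,\omega_\tau\Big)=(\Phi\Phi^*)_0 .
\end{equation}
Here $\cl$ is Clifford multiplication with the conventions of \cite{KMbook}, so that $\cl(i\omega_\tau/2)=\mathrm{diag}(1,-1)$. These are the Seiberg--Witten equations $\cl(\frac12F^+_{A^t}-\eta)=(\Phi\Phi^*)_0$, where $A^t$ is the induced connection on the determinant line and
\[
\eta=\tfrac12F^+_{A_1^t}-F^+_{a_1}-\tfrac{ir}4\kappa\,\omega_\tau .
\]

We use two standard identities for sections of $E$ on an almost K\"ahler manifold:
\begin{equation}\label{identities}
2\dbar_a^*\dbar_a=\nabla_a^*\nabla_a-i\Lambda F_a,\qquad \dbar_a^2=F_a^{0,2}+\fn\circ\nabla_a .
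\end{equation}
The bundle map $\fn$ is determined by the Nijenhuis tensor. Fix a bound $n_0$ for $|\fn|$ valid for all $\tau$, and fix $r\ge\max(1,16n_0^2)$. Below, $c$ denotes positive constants independent of $\tau$ and of the solution, and $\|\cdot\|$ is the $L^2$ norm on $N_\tau$.

\begin{lemma}\label{energylemma}
For $\fu=\overline\ft$ and large $\tau$, the equations \eqref{SW} have no solution. For $\fu=\ft$, every solution satisfies $|\Phi|\le c$, $\|db\|\le c$ and
\[
\calE:=\int\psi^2\Big(|\nabla_a\alpha|^2+(r-|\alpha|^2)^2+|\beta|^2\Big)\le c .
\]
\end{lemma}

\begin{proof}
Consider a solution for either choice of $\fu$. The scalar curvature and $\eta$ are uniformly bounded, so the Weitzenb\"ock formula and the maximum principle give $|\Phi|\le c$.

On the support of $\psi$ we have $\kappa=1$, and \eqref{SW} gives
\begin{equation}\label{components}
\dbar_a\alpha+\dbar_a^*\beta=0,\qquad i\Lambda F_a=\tfrac12\big(r-|\alpha|^2+|\beta|^2\big),\qquad 2F_a^{0,2}\alpha=|\alpha|^2\beta .
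\end{equation}
Take the real $L^2$ inner product of the first equation with $2\dbar_a(\psi^2\alpha)$. By \eqref{identities} and the third equation,
\[
\int\psi^2\Big(|\nabla_a\alpha|^2-i\Lambda F_a|\alpha|^2+|\alpha|^2|\beta|^2\Big)=-R,
\]
where
\[
R=\re\int\big\langle\nabla_a\alpha,\,d(\psi^2)\otimes\alpha\big\rangle+2\re\int\big\langle\beta,\,\fn(\nabla_a(\psi^2\alpha))\big\rangle .
\]
Add $r\int\psi^2\,i\Lambda F_a$ to both sides and use the second equation of \eqref{components}. This gives
\begin{equation}\label{energyidentity}
\int\psi^2\Big(|\nabla_a\alpha|^2+\tfrac12(r-|\alpha|^2)^2+\tfrac12|\alpha|^2|\beta|^2+\tfrac r2|\beta|^2\Big)
=r\int\psi^2\,iF_a\wedge\omega_\tau-R .
\end{equation}
The form $d\psi$ is supported in the fixed region $[2,3]\times Y$, and $|\Phi|\le c$. Hence
\[
|R|\le\tfrac12\int\psi^2|\nabla_a\alpha|^2+4n_0^2\int\psi^2|\beta|^2+c .
\]
By the choice of $r$, the identity \eqref{energyidentity} yields
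\begin{equation}\label{firstbound}
\tfrac14\calE\le r\int\psi^2\,iF_a\wedge\omega_\tau+c .
\end{equation}

Next we bound the curvature. On the fixed region $V\cup([1,3]\times Y)$, the equations give $|d^+b|\le c$. Outside it they give $|F_a^+|\le c\big(\big|r-|\alpha|^2\big|+|\beta|\big)$. Since $N_\tau$ is closed and $\|F_{a_1}\|\le c$, we obtain
\begin{equation}\label{curvaturebound}
\|db\|^2=2\|d^+b\|^2\le c(1+\calE).
\end{equation}
The form $\psi^2\omega_\tau-\Omega_\tau$ is independent of $\tau$ and is supported in $[1,3]\times Y$, where $F_a=db$. Therefore
\begin{equation}\label{fluxbound}
\int\psi^2\,iF_a\wedge\omega_\tau\le\int iF_a\wedge\Omega_\tau+c\|db\| .
\end{equation}

On the support of $\Omega_\tau$ we have $2F_a=F_{A^t}-F_{A_0^t}$. Lemma~\ref{classlemma} evaluates the contribution of the first term. The same lemma with $V=W$, so that $N=\CP^2$, evaluates that of the second. We find
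\[
\int iF_a\wedge\Omega_\tau=\pi\tau^2\big(c_1(\fu)\cdot\ell-3\big)=
\begin{cases}0,&\fu=\ft,\\-6\pi\tau^2,&\fu=\overline\ft.\end{cases}
\]
Combining this with \eqref{firstbound}, \eqref{curvaturebound} and \eqref{fluxbound} gives
\[
\tfrac14\calE\le c\sqrt{1+\calE}+\pi r\tau^2\big(c_1(\fu)\cdot\ell-3\big).
\]
For $\fu=\overline\ft$ this is impossible when $\tau$ is large. For $\fu=\ft$ it bounds $\calE$, and then \eqref{curvaturebound} bounds $\|db\|$.
\end{proof}

\subsection{Existence of solutions}

Since $\fs$ is sharp, the moduli space for $\ft$ has expected dimension
\[
\tfrac14\big(c_1(\ft)^2-2\chi(N)-3\sigma(N)\big)=b_1(N).
\]
Let $\gamma$ be a loop in $N$, and let $\theta$ be a closed $3$-form Poincar\'e dual to it. The gauge invariant function
\[
\mathrm{hol}_\theta(b)=\int ib\wedge\theta\in\R/2\pi\Z
\]
defines, up to sign, the usual degree one class $\mu(\gamma)$ on the configuration space. Let $SW^\pm(\fu)$ be the invariants, in the two chambers, obtained by evaluating the product of these classes over a basis of $H_1(N)/\mathrm{torsion}$. The wall crossing formula of Okonek and Teleman \cite{OT}, in the case where the expected dimension is $b_1$, and charge conjugation give
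\begin{equation}\label{wallcrossing}
SW^+(\ft)-SW^-(\ft)=\pm1,\qquad SW^+(\ft)=\pm SW^-(\overline\ft).
\end{equation}

\begin{lemma}\label{existencelemma}
For large $\tau$, the equations \eqref{SW} for $\ft$ have a solution. If $\gamma$ is non-zero in $H_1(N;\Q)$, then $\mathrm{hol}_\theta$ takes every value on the set of solutions.
\end{lemma}

\begin{proof}
Let $\zeta$ be the self-dual harmonic form on $N_\tau$ with $\|\zeta\|=1$ and $[\zeta]\cdot\ell>0$. Since $[\zeta]^2=1$ and $\ell^\perp$ is negative definite, we have $[\zeta]\cdot\ell\ge1$. The chamber of \eqref{SW} is determined by the sign of
\[
\int i\big(\tfrac12F_{A^t}-\eta\big)\wedge\zeta=\int\big(iF_{a_1}-\tfrac r4\kappa\,\omega_\tau\big)\wedge\zeta\le c-\tfrac r4\tau^2 .
\]
Here we used Lemma~\ref{classlemma} and the bound $\|\kappa\omega_\tau-\Omega_\tau\|\le c$. So for large $\tau$ the equations lie in the negative chamber, for both $\ft$ and $\overline\ft$.

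Lemma~\ref{energylemma} gives $SW^-(\overline\ft)=0$. By \eqref{wallcrossing}, $SW^-(\ft)=\pm1$. For generic perturbations near $\eta$ the moduli space is therefore non-empty, and $\mu(\gamma)$ is non-zero on it whenever $\gamma\neq0$ in $H_1(N;\Q)$. A map to the circle which is not null-homotopic is onto. Both conclusions pass to $\eta$ itself by compactness of the moduli spaces.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition~\ref{sharpproposition}]
Take solutions $(b_\tau,\Phi_\tau)$ for $\ft$ with $\tau\to\infty$, and restrict them to $C$. In terms of the fixed, undilated metric on $C$, Lemma~\ref{energylemma} says that $|\alpha_\tau|\le c$ and
\[
\int_C|db_\tau|^2\le c,\qquad
\int_C|\nabla_{a_1+b_\tau}\alpha_\tau|^2\le c\tau^{-2},\qquad
\int_C(r-|\alpha_\tau|^2)^2\le c\tau^{-4}.
\]
Apply gauge transformations on $C$ so that $d^*b_\tau=0$, the normal component of $b_\tau$ vanishes on $\bdy C$, and the harmonic part of $b_\tau$ is bounded. Then $b_\tau$ is bounded in the Sobolev space $L^2_1(C)$; see \cite[\S5.1]{KMbook}. Since $|\alpha_\tau|\le c$, the sections $\alpha_\tau$ are bounded in $L^2_1$ as well.

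A subsequence converges weakly in $L^2_1$ and strongly in $L^2$ to a pair $(b_\infty,\alpha_\infty)$ with
\[
d^*b_\infty=0,\qquad\nabla_{a_1}\alpha_\infty+b_\infty\alpha_\infty=0,\qquad|\alpha_\infty|^2=r\ \text{ almost everywhere}.
\]
Differentiating the second equation gives $(F_{a_1}+db_\infty)\alpha_\infty=0$, so $db_\infty=-F_{a_1}$. By elliptic regularity $b_\infty$ is smooth in $\Int C$, and then so is $\alpha_\infty$. Thus $\alpha_\infty$ is a nowhere vanishing parallel section of $E$ over $\Int C$. In particular $E$ is trivial, so $\fs|_{X_0}=\ft|_{X_0}$ is the canonical spin$^c$ structure.

Finally, let $\gamma$ be a loop in $\Int X_0$, and choose its dual form $\theta$ with compact support in $\Int C$. Then $\mathrm{hol}_\theta$ is invariant under all gauge transformations defined on $\Int C$. Any two unitary connections on $E|_{\Int C}$ which admit non-zero parallel sections are gauge equivalent. Hence $\mathrm{hol}_\theta(b_\infty)$ has the same value $s_0$ for every limit obtained as above.

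If $\gamma$ were non-zero in $H_1(Z;\Q)=H_1(N;\Q)$, Lemma~\ref{existencelemma} would let us choose the solutions with $\mathrm{hol}_\theta(b_\tau)=s_0+\pi$ for all large $\tau$. Since $\mathrm{hol}_\theta$ is continuous in $L^2$, the limit would have the same value, a contradiction.
\end{proof}

\end{document}
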